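\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Construction}[Theorem]{Construction}
\newtheorem{Problem}[Theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\Bbbk}
\newcommand{\U}{\mathcal U}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}

\title[The isomorphism problem]{The isomorphism problem for upper cluster algebras and for smooth affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two isomorphism problems have no algorithmic solution.
(i) There is a skew-symmetric integer matrix $B_0$ for which it is undecidable whether the upper cluster algebra with principal coefficients of a given matrix is isomorphic, as a ring, to that of $B_0$.
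(ii) There is a smooth affine variety $Y_0$ over $\Q$ for which it is undecidable whether a given smooth affine variety is isomorphic to $Y_0$, over $\Q$ or over any extension field.

In both cases a degree estimate shows that every isomorphism is accounted for by exchange relations. For (i) we combine an estimate on Newton polytopes with the fact that upper cluster algebras have no nonzero locally nilpotent derivations. For (ii) we use exchange relations of Markov type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and preliminaries}

\subsection{Introduction}

A cluster algebra is specified by one integer matrix, and much work has gone into making the resulting rings computable. Li and Pan \cite{LP} use Newton polytopes to give recurrences for cluster variables and to construct a basis of the upper cluster algebra $\U(B)$ with principal coefficients. The theta functions of \cite{GHKK} serve a similar purpose. These tools describe one algebra at a time. The next question is how to compare two of them: given $B$ and $B'$, are the rings $\U(B)$ and $\U(B')$ isomorphic?

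Earlier algorithmic work concerns seeds and not rings; see \cite[Problem 2.6.12]{FWZ}, the hardness results of \cite{So}, and the rank four results of \cite{AHJL}. A ring isomorphism need not respect clusters, and one variety can carry inequivalent cluster structures \cite{Zh}. So results on mutation classes do not by themselves settle the question for rings. Our first theorem is that it has no algorithmic answer.

The same idea reaches beyond cluster algebras. For the Markov quiver, mutations act as Vieta involutions on the level sets of $(x_1^2+x_2^2+x_3^2)/x_1x_2x_3$, the element discussed in \cite{Zh} and \cite[Section 6]{LP}. Using such involutions in many variables, we show that isomorphism of smooth affine varieties is undecidable. The isomorphism problem for varieties is recorded as open in Poonen's survey \cite{Po2}. The closest results we know are the undecidability of the existence of an automorphism sending a point into a subvariety \cite{Po1}, and of the existence of an embedding \cite{KC}.

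Several ingredients are borrowed. Undecidability enters through Mihailova's fibre product \cite{Mi}, which has been applied to orbit problems for matrix groups in \cite{BMV}. The realization of reflections by mutations follows Inoue, Ishibashi and Oya \cite{IIO}. The passage from locally nilpotent derivations to gradings is as in \cite{AG}. Lemma \ref{gap} was suggested by the reading of denominator vectors as edge lengths of Newton polytopes in \cite[Section 5]{LP}, although no result of \cite{LP} is used. The descent in Proposition \ref{aut} is Markov's, in the polynomial form of \cite{HTZ}. Marking a tangent direction at a fixed point is a device of \cite{Le,DO}, and the varieties $Y_w$ are affine modifications in the sense of \cite{KZ}.

\subsection{Notions and notations on cluster algebras and gradings}

Write $[1,n]=\{1,\dots,n\}$ and $[a]_+=\max(a,0)$. Throughout, $\kk$ is a field of characteristic zero.

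Let $B=(b_{ij})$ be a skew-symmetric integer matrix of size $n$. Mutation in direction $j$ negates row $j$ and column $j$, and adds $\phi(b_{vj},b_{jv'})$ to every other entry $b_{vv'}$, where
\[\phi(a,b)=[a]_+[b]_+-[-a]_+[-b]_+ .\]
Consider the cluster pattern of $B$ with principal coefficients $y_1,\dots,y_n$ \cite{FZ4}. The \textbf{upper cluster algebra} $\U(B)$ consists of the elements that are Laurent polynomials over $\Z[y^{\pm1}]$ in every cluster. We use two standard facts.

\begin{itemize}
\item[(F1)] For every seed, $\U(B)$ is the intersection of the Laurent rings of its cluster and of the $n$ adjacent clusters. This holds because the extended exchange matrix has full rank \cite[Corollary 1.9]{BFZ}.
\item[(F2)] The $C$-matrix of every seed lies in $GL_n(\Z)$ \cite{DWZ,NZ}.
\end{itemize}

Suppose $B'$ is obtained from $B$ by mutations and relabelling. By (F2), a monomial change of the variables $y$ turns the exchange binomials of the new seed into unit multiples of those of $B'$ with principal coefficients. So (F1) gives $\U(B')\cong\U(B)$.

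Since we compare different cluster structures on one ring, the following notion is convenient.

\begin{Definition}
Let $K$ be a field of characteristic zero and $U$ a $K$-algebra without zero divisors. A \textbf{seed of $U$} consists of free generators $X=(x_1,\dots,x_n)$ of $\operatorname{Frac}U$ over $K$, a skew-symmetric integer matrix $B$ with no zero column, and binomials
\[P_j=p_j^+\prod_i x_i^{[b_{ij}]_+}+p_j^-\prod_i x_i^{[-b_{ij}]_+},\qquad p_j^\pm\in K^\times,\]
such that $U=K[X^{\pm1}]\cap\bigcap_jK[X_j^{\pm1}]$. Here $X_j$ is obtained from $X$ by replacing $x_j$ with $P_j/x_j$.
\end{Definition}

If $B$ has no zero column and $K=\kk(y)$, then by (F1) every seed of the cluster pattern is a seed of $K\otimes_{\Z[y^{\pm1}]}\U(B)$.

For any seed of $U$, the elements $x_j$ and $P_j/x_j$ lie in $U$. Write $f\in U$ as $\sum_mf_mx_j^m$, with $f_m$ a Laurent polynomial in the other variables. Expanding in $X_j$ shows that
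\begin{equation}\label{div}
P_j^{\,m}\ \text{ divides }\ f_{-m}\qquad\text{for all } m>0 .
\end{equation}
We say that $f$ has a \textbf{pole along $x_j$} if $f_{-m}\ne0$ for some $m>0$.

A vector $d\in\Z^n$ with $Bd=0$ makes every $P_j$ homogeneous for $\deg_dx_i=d_i$. It therefore defines a grading of $U$ with $K$ in degree zero.

\subsection{Main contents}

Section 2 prepares the group theory. Section 3 proves rigidity results for algebras with a seed, including the following.

\smallskip\noindent
$\spadesuit$ \textbf{(Proposition \ref{lnd})} A $K$-algebra with a seed has no nonzero locally nilpotent $K$-derivation.

\smallskip
Sections 4 and 5 contain the two main results. They are independent of each other.

\smallskip\noindent
$\spadesuit$ \textbf{(Theorem \ref{mainA})} There is a skew-symmetric integer matrix $B_0$ such that no algorithm decides, given a skew-symmetric integer matrix $B$ of the same size, whether the rings $\U(B)$ and $\U(B_0)$ are isomorphic.

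\smallskip\noindent
$\spadesuit$ \textbf{(Theorem \ref{mainB})} There is a smooth, geometrically irreducible affine variety $Y_0$ over $\Q$ such that, for every $\kk$, no algorithm decides whether a given smooth affine variety over $\Q$ becomes isomorphic to $Y_0$ over $\kk$.

\smallskip
The proofs do not cover the cluster algebra generated by the cluster variables, nor projective varieties; see Problem \ref{prob}.

\section{Some conclusions from group theory}

Let $F_k$ be the free product of $k$ groups of order two, with generators $s_1,\dots,s_k$. A symmetric integer $k\times k$ matrix $E$ with diagonal entries $1$ defines a representation $F_k\to GL_k(\Z)$ by
\begin{equation}\label{rho}
s_i\cdot\lambda=\lambda-2\lambda_iEe_i .
\end{equation}
Every element of $F_k$ acts trivially on $\Q^k/\operatorname{im}E$.

\begin{Lemma}\label{inv}
There is a finitely presented group $\Gamma$ with unsolvable word problem that is generated by finitely many involutions.
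\end{Lemma}

\begin{proof}
By the Novikov--Boone theorem \cite[Chapter IV]{LS} there is a finitely presented group $\Gamma_0$ with unsolvable word problem. For each generator $g$, adjoin a generator $t$ and the relations $t^2=(tg)^2=1$. This amalgamates the group with a dihedral group along $\langle g\rangle$, so $\Gamma_0$ embeds in the resulting group $\Gamma$. The involutions $t$ and $tg$ generate $\Gamma$.
\end{proof}

\begin{Proposition}\label{group}
There are an odd integer $k\geq7$, singular symmetric $k\times k$ matrices $E^1,E^2$ with odd entries and diagonal entries $1$, and nonzero vectors $\xi^1,\xi^2\in\Z^k$ with the following property. For $c=1,2$, let $\rho^c$ be the representation \eqref{rho} defined by $E^c$, let $N_c$ be its kernel, and let $\bar N_c$ be the stabilizer of the line $\Q\xi^c$. Then $\bar N_1$ and $\bar N_2$ are normal in $F_k$, and membership is undecidable both for $N_1N_2$ and for $\bar N_1\bar N_2$.
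\end{Proposition}

\begin{proof}
\emph{Two retractions.} Write $\Gamma*\Z/2*\Z/2=F_m/N$, where $m\geq3$ and $N$ is the normal closure of finitely many words $r_b$. List the pairs
\[(s_a,s_a)\qquad\text{and}\qquad(s_a,\ r_bs_ar_b^{-1}),\qquad a\in[1,m],\]
starting with $(s_1,s_1),\dots,(s_m,s_m)$. Repeat entries until the length $k$ of the list is odd and exceeds $m+3$. Call the pairs $(u_i^1,u_i^2)$, and let $\theta_c:F_k\to F_m$ be the retraction $s_i\mapsto u_i^c$.

The quotient of $F_k$ by $\ker\theta_1\ker\theta_2$ is obtained from $F_m$ by imposing $u_i^1=u_i^2$, that is, by making the $r_b$ central. It is therefore a central extension of $F_m/N$.

\emph{The matrices.} Give $M=\Z^m$ the symmetric form with $(e_a,e_a)=1$ and $(e_a,e_b)=-1$ for $a\neq b$. It is nondegenerate of signature $(m-1,1)$. Let $s_a$ act by $x\mapsto x-2(x,e_a)e_a$.

The vector $\xi=-\sum_ae_a$ pairs positively with every $e_a$. By Tits' theorem \cite[5.13]{Hu} its stabilizer in $F_m$ is trivial. Also $(\xi,\xi)<0$, and reflections in vectors of positive norm preserve each half of the negative cone. So no element sends $\xi$ to $-\xi$, and the stabilizer of the line $\Q\xi$ is trivial.

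The element $u_i^c$ is the reflection in a vector $\alpha_i^c\in M$ of norm $1$, and we take $\alpha_a^c=e_a$ for $a\leq m$. Put $E^c_{ij}=(\alpha_i^c,\alpha_j^c)$. Since $(x,x')\equiv(\sum x_a)(\sum x'_a)$ modulo $2$, all entries of $E^c$ are odd. The matrix $E^c$ is singular because $k>m$.

The map $\iota_c:x\mapsto((x,\alpha_i^c))_i$ identifies $M\otimes\Q$ with $\operatorname{im}E^c$, and $\iota_c(\theta_c(w)x)=\rho^c(w)\iota_c(x)$. Put $\xi^c=\iota_c(\xi)$. Then $\bar N_c=\ker\theta_c$, which is normal and contains $N_c$. Elements of $\bar N_c$ act trivially on $\operatorname{im}E^c$ and on $\Q^k/\operatorname{im}E^c$, so $\bar N_c/N_c$ is abelian.

\emph{Undecidability.} By the above, the kernel of $F_k/N_1N_2\to F_m/N$ is solvable of derived length at most $3$. Let $t\in F_m$ be the product of the generators of the two extra factors $\Z/2$. Given a word $v$ in the generators of $\Gamma$, put $v_j=t^jvt^{-j}$ and
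\[v^*=\bigl[[[v_1,v_2],[v_3,v_4]],\ [[v_5,v_6],[v_7,v_8]]\bigr].\]
If $v=1$ in $\Gamma$, then all $v_j$ lie in that solvable kernel, so $v^*\in N_1N_2$.

Suppose $v\neq1$ in $\Gamma$. The subgroups $t^j\Gamma t^{-j}$ of $F_m/N$ generate their free product, and nontrivial elements of different free factors do not commute. So $v^*\neq1$ in $F_m/N$, and hence $v^*\notin\bar N_1\bar N_2$.

Thus a membership test for either subgroup would solve the word problem of $\Gamma$.
\end{proof}

The data of Proposition \ref{group} are fixed from now on.

\section{Rigidity of algebras with a seed}

In this section $U$ is a $K$-algebra with a seed $(X,B,P)$.

\subsection{The volume form}

Let $\Omega_X=\bigwedge_i dx_i/x_i$. Its role in the geometry of cluster varieties is explained in \cite{GHK}.

\begin{Lemma}\label{form}
The ring $U$ is a Krull domain with $U^\times=K^\times$. For every prime $\mathfrak p$ of height one, $\Omega_X$ generates the module of $n$-forms of $U_{\mathfrak p}$ over $K$.
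\end{Lemma}

\begin{proof}
The ring $U$ is a finite intersection of Laurent rings with the same fraction field. So it is a Krull domain, and each $U_{\mathfrak p}$ is a localization of one of these Laurent rings \cite[Theorem 12.3]{Ma}. Since $P_j$ does not involve $x_j$, we have $\Omega_{X_j}=-\Omega_X$. This gives the last assertion.

A unit of $U$ is a scalar times a monomial in $X$, and likewise in every $X_j$. As $P_j$ is not a monomial, the exponent of $x_j$ is zero.
\end{proof}

\begin{Proposition}\label{lnd}
Every locally nilpotent $K$-derivation of $U$ is zero.
\end{Proposition}

\begin{proof}
Suppose there is a nonzero one, and let $L$ be the fraction field of its kernel. Localizing $U$ at the nonzero elements of the kernel gives a polynomial ring $L[T]$ \cite[Chapter 1]{Fr}. Choose a transcendence basis $z_1,\dots,z_{n-1}$ of $L$ over $K$ and write
\[\Omega_X=g\;dT\wedge dz_1\wedge\dots\wedge dz_{n-1},\qquad g\in L(T).\]
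Maximal ideals of $L[T]$ come from height one primes of $U$. By Lemma \ref{form}, $g$ is a unit at each of them, so $g\in L^\times$.

On the other hand, in each form $dx_i/x_i$ the coefficient of $dT$ vanishes at $T=\infty$, and the coefficients of the $dz_l$ are regular there. Hence $g$ vanishes at $T=\infty$, a contradiction.
\end{proof}

\begin{Lemma}\label{linear}
Let $(X',B',P')$ be another seed of $U$ such that every $x'_j$ is a $K$-linear form in $X$. Then, after reordering, $x_j'\in K^\times x_j$ for all $j$, and each column of $B'$ is plus or minus the corresponding column of $B$.
\end{Lemma}

\begin{proof}
By Lemma \ref{form}, $\Omega_{X'}/\Omega_X$ is a unit of $U$, hence a scalar. The Jacobian of $X'$ with respect to $X$ is also a scalar. So $\prod x_j'$ is proportional to $\prod x_j$, and the first assertion follows from unique factorization.

Consider the elements of $U$ with a pole of order at most one along $x_j$. By \eqref{div}, their coefficients of $x_j^{-1}$ generate the ideal $(P_j)$ in the Laurent ring of the other variables. So $P_j$ and $P'_j$ agree up to a scalar and a monomial. The difference of the two exponents of $P_j$ is column $j$ of $B$.
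\end{proof}

\subsection{A gap in degrees}

By \eqref{div}, a pole along $x_j$ forces a face of the Newton polytope to contain a translate of a multiple of the Newton segment of $P_j$. If $P_j$ has large degree, this forces the whole element to have large degree.

\begin{Lemma}\label{gap}
Let $J\subseteq[1,n]$, and suppose that its indicator vector $d$ satisfies $Bd=0$. Suppose $D\geq1$ and $\deg_dP_j\geq D+n$ for all $j\in J$. If $f\in U$ is homogeneous for $d$ and has a pole along some $x_j$ with $j\in J$, then $\deg_df\geq D$. In particular, all nonzero homogeneous elements have nonnegative degree.
\end{Lemma}

\begin{proof}
Let $m\geq1$ be the largest order of a pole of $f$ along the variables indexed by $J$, attained at $j$. By \eqref{div}, the coefficient of $x_j^{-m}$ is $P_j^mg$ with $g\neq0$ homogeneous. No variable divides $P_j$, so $g$ has poles of order at most $m$ along the other variables indexed by $J$. Therefore
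\[\deg_df\ \geq\ m\deg_dP_j-m|J|\ \geq\ D .\]
An element with no such pole visibly has nonnegative degree.
\end{proof}

Let $h=(1,\dots,1)$. When Lemma \ref{gap} applies with $J=[1,n]$, every $h$-homogeneous element of degree less than $D$ is a polynomial in $X$.

\begin{Proposition}\label{grad}
Suppose that $Bh=0$ and $\deg_hP_j\geq n+2$ for all $j$. Then every $\Z$-grading of the $K$-algebra $U$ is defined by a vector in $\ker B$.
\end{Proposition}

\begin{proof}
Let $\partial$ be the derivation that multiplies the degree $e$ part of the given grading by $e$. It is locally finite. It is determined by its values on $X$, so it is a finite sum $\sum_m\partial_m$ of derivations of $U$ that are homogeneous of $h$-degree $m$.

Suppose that the largest $m$ with $\partial_m\neq0$ is positive. For $h$-homogeneous $f$, the element $\partial_m^{\,l}f$ is the component of $\partial^{\,l}f$ in degree $\deg_hf+lm$. All $\partial^{\,l}f$ lie in one finite-dimensional space, so $\partial_m^{\,l}f=0$ for large $l$. This contradicts Proposition \ref{lnd}. In the same way the smallest $m$ is not negative. So $\partial$ preserves $h$-degrees.

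By Lemma \ref{gap}, the part of $h$-degree $1$ is the span of $X$. Hence the automorphism $2^{\partial}$ sends $X$ to linear forms in $X$. It carries our seed to another seed of $U$, so by Lemma \ref{linear} it permutes the lines $Kx_j$. Some power of it preserves each line. Therefore each $x_j$ is homogeneous for the given grading, say of degree $d_j$.

The homogeneous components of $P_j/x_j$ lie in $U$. By \eqref{div}, a monomial divided by $x_j$ does not lie in $U$ unless the monomial involves $x_j$. So $P_j$ is homogeneous for every $j$, which means $Bd=0$.
\end{proof}

\section{The isomorphism problem for upper cluster algebras}

\subsection{Construction of the exchange matrices}

Let $G=(\Z/2)^2$, written multiplicatively, with nontrivial characters $\chi_1,\chi_2,\chi_3$. Put $E^3=E^1$ and $\rho^3=\rho^1$. For a pair $\gamma=(\gamma^1,\gamma^2)$ of matrices in $GL_k(\Z)$, put $\gamma^3=\gamma^1$. Let
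\[H=\{(\rho^1(w),\rho^2(w))\mid w\in F_k\},\qquad n=14k,\qquad D=4^n .\]

\begin{Construction}\label{con}\upshape
We choose three matrices $a$, $A$ and $C$, once and for all.

(1) Let $\Sigma=[1,k]\times G$. Define a symmetric matrix $a$ on $\Sigma$ by $a_{(i,g),(i,g')}=0$ and
\[a_{(i,g),(j,g')}=\ell\,(i+j)-\sum_{c:\ \chi_c(gg')=1}E^c_{ij}\qquad(i\neq j).\]
The sum of row $(i,g)$ depends only on $i$. Take the integer $\ell$ so large that these $k$ sums are distinct and all entries with $i\neq j$ are at least $D+n$. Orthogonality of characters gives
\begin{equation}\label{fourier}
\sum_{g\in G}\chi_c(g)\,a_{(i,g),(j,g')}=-2\chi_c(g')E^c_{ij}\qquad(i\neq j).
\end{equation}

(2) Let $A$ be a nonsingular skew-symmetric matrix on $\Sigma$ with $|A_{pq}|=a_{pq}$. Such a matrix exists. Indeed, the graph of nonzero entries of $a$ has a perfect matching. So the Pfaffian is a nonzero multilinear polynomial in the signs, and it is nonzero for some choice of signs.

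(3) Let $R=\{1,2,3\}\times[1,k]\times\{\pm1\}$. Choose a skew-symmetric integer matrix $C$ on $R$ with zero row sums such that:
\begin{itemize}
\item the absolute values of the entries above the diagonal are distinct and at least $D+n$;
\item the $3k\times3k$ matrix $\bar C$, obtained by summing over the signs in both indices, has rank $3k-1$.
\end{itemize}
A large multiple of a general matrix with zero row sums will do. Indeed, the matrices of oriented triangles show that no entry vanishes identically and no two entries agree identically up to sign. Also $\bar C$ can be any skew-symmetric matrix with zero row sums, and $3k$ is odd.

For a pair $\gamma$ as above, let $B_\gamma$ be the skew-symmetric matrix on the $n$-element set $(\Sigma\times\{\pm1\})\sqcup R$ with
\[b_{(p,\epsilon),(q,\epsilon')}=\epsilon\epsilon'A_{pq},\qquad
b_{(c,r,\eta),(i,g,\epsilon)}=\eta\,\chi_c(g)\,\gamma^c_{ir},\qquad
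b_{uu'}=C_{uu'}\quad(u,u'\in R).\]
The index set is the union of the \textbf{classes} $I_0=R$ and $I_i=\{i\}\times G\times\{\pm1\}$ for $i\in[1,k]$.
\end{Construction}

\begin{Lemma}\label{kernel}
The kernel of $B_\gamma$ consists of the vectors that are constant on each class.
\end{Lemma}

\begin{proof}
Such vectors are in the kernel, because the signs $\epsilon$ and $\eta$ cancel and $C$ has zero row sums. Conversely, let $B_\gamma d=0$.

The difference of rows $(p,1)$ and $(p,-1)$ gives $\sum_qA_{pq}(d_{q,1}-d_{q,-1})=0$. So $d_{q,1}=d_{q,-1}$; call this number $d_q$. The sum of the two rows, for $p=(i,g)$, gives
\[\sum_c\chi_c(g)\sum_r\gamma^c_{ir}\,(d_{c,r,1}-d_{c,r,-1})=0 .\]
The characters are independent and $\gamma^c$ is invertible, so $d_{c,r,1}=d_{c,r,-1}$.

The sums of rows $(c,r,1)$ and $(c,r,-1)$ now say that $\bar C$ kills the vector of these common values. So $d$ is constant on $R$. Row $(c,r,1)$ then reads $\sum_i\gamma^c_{ir}\sum_g\chi_c(g)d_{i,g}=0$. Hence $\sum_g\chi_c(g)d_{i,g}=0$ for all $c$ and $i$, and $d$ is constant on $I_i$.
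\end{proof}

For $i\in[1,k]$, the $i$-th \textbf{switch} is the following operation: mutate once at each element of $I_i$, then exchange the labels $(i,g,1)$ and $(i,g,-1)$ for all $g$.

\begin{Lemma}\label{switch}
The $i$-th switch transforms $B_\gamma$ into $B_{\gamma'}$, where $\gamma'^c=\rho^c(s_i)\gamma^c$.
\end{Lemma}

\begin{proof}
The entries within $I_i$ vanish. So these mutations commute and their effects on the other entries add up. We use the identities
\[\phi(-a,-b)=-\phi(a,b),\qquad\phi(a,b)+\phi(a,-b)=a|b| .\]

For an entry between two indices outside $R\cup I_i$, the contributions of $(p,1)$ and $(p,-1)$ cancel, by the first identity.

Consider the entry between $(c,r,\eta)$ and $(j,g',\epsilon)$ with $j\neq i$. By the second identity and \eqref{fourier}, it increases by
\[\sum_g\eta\,\chi_c(g)\gamma^c_{ir}\,a_{(i,g),(j,g')}=-2\eta\,\chi_c(g')E^c_{ji}\gamma^c_{ir}.\]

Consider the entry between $(c,r,\eta)$ and $(c',r',\eta')$. There is $g_0\in G$ with $\chi_c(g_0)=\chi_{c'}(g_0)=-1$. The contributions of $(i,g,\epsilon)$ and $(i,gg_0,\epsilon)$ cancel, by the first identity.

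Finally, the rows and columns of $I_i$ are negated. The relabelling restores their entries outside $R$, and their entries with $R$ stay negated. Altogether $\gamma^c_{jr}$ becomes $\gamma^c_{jr}-2E^c_{ji}\gamma^c_{ir}$ for every $j$, including $j=i$.
\end{proof}

\subsection{Main theorem on upper cluster algebras}

Write $B_0$ for the matrix $B_\gamma$ with $\gamma=(1,1)$.

\begin{Theorem}\label{mainA}
For $\gamma=(1,\gamma^2)$ the following are equivalent:
\begin{itemize}
\item[(a)] $\gamma\in H$;
\item[(b)] $\U(B_\gamma)\cong\U(B_0)$ as rings;
\item[(c)] $\kk\otimes\U(B_\gamma)\cong\kk\otimes\U(B_0)$ as $\kk$-algebras.
\end{itemize}
Consequently, no algorithm decides (b), or (c), from the matrix $B_\gamma$.
\end{Theorem}

\begin{proof}
For $w\in F_k$, the pair $(1,\rho^2(w))$ lies in $H$ exactly when $w\in N_1N_2$. So the last assertion follows from the equivalence and Proposition \ref{group}.

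By Lemma \ref{switch}, (a) implies that $B_\gamma$ is obtained from $B_0$ by mutations and relabelling, which gives (b). Clearly (b) implies (c). Assume (c).

\emph{Step 1: one algebra with two seeds.} By Lemma \ref{form}, the subalgebra $\kk[y^{\pm1}]$ is the span of the units. So the isomorphism preserves it. After localizing, we have a single algebra $U$ over $K=\kk(y)$ with two seeds: one with matrix $B_0$, and one with matrix $B_\gamma$ and cluster $X'$.

Call a seed of $U$ a \emph{translate} if it is obtained from the first seed by switches. Its matrix is $B_\beta$ for some $\beta\in H$. By Lemma \ref{kernel}, a translate defines a $\Z^{k+1}$-grading of $U$ in which the variables of class $I_l$ have degree $\omega_l$, the $l$-th basis vector.

Every column of every $B_\beta$ has an entry of absolute value at least $D+n$, and a column indexed by $R$ has such an entry in a row indexed by $R$. So Lemma \ref{gap} applies with $J$ the whole index set, and also with $J=R$. Thus, in any translate, the degree $\lambda=\sum_l\lambda_l\omega_l$ of a nonzero homogeneous element satisfies
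\begin{equation}\label{nonneg}
|\lambda|:=\sum_l\lambda_l\geq0\qquad\text{and}\qquad\lambda_0\geq0 .
\end{equation}
Moreover, the element is a polynomial in the cluster of that translate if $|\lambda|<D$.

The same statements hold for the second seed. Let $h'$ be the grading in which all $x'_j$ have degree $1$. By Proposition \ref{grad}, the two seeds define the same $\Z$-gradings of $U$. So every $x_j'$ is homogeneous for the $\Z^{k+1}$-grading, and the $h'$-degree is a linear function of $\lambda$.

\emph{Step 2: descent.} Let $f=\prod_jx'_j$, of degree $\lambda$. For $i\geq1$, the binomials $P_j$ with $j\in I_i$ have a common degree $\sum_{l\neq i}m_l\omega_l$. Indeed, $m_l$ is half the sum of the absolute values of the entries of column $j$ in the rows of $I_l$, and this does not depend on $j\in I_i$. We have $\sum m_l\geq D+n$.

The $i$-th switch replaces $\omega_i$ by $-\omega_i+\sum m_l\omega_l$. So the new translate defines the same grading in a new basis, and $|\lambda|$ changes by $\lambda_i(\sum m_l-2)$.

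If $\lambda_i<0$, this change is negative. By \eqref{nonneg}, after finitely many switches we reach a translate in which all $\lambda_l\geq0$. Let $X$ be its cluster and $B_\beta$ its matrix.

\emph{Step 3: the two clusters span the same space.} The graded piece $U_\lambda$ contains all monomials in $X$ of degree $\lambda$. So
\[\dim_KU_\lambda\geq\prod_l(\lambda_l+1)>|\lambda| .\]
On the other hand, all elements of $U_\lambda$ have $h'$-degree $n<D$, since $f$ does. They are therefore polynomials of degree $n$ in $X'$, and
\[\dim_KU_\lambda\leq\binom{2n-1}{n}<4^n=D .\]
Hence $|\lambda|<D$. By \eqref{nonneg}, each factor $x'_j$ of $f$ also has total degree less than $D$. So it is a polynomial in $X$.

Each $x_i$ is homogeneous for $h'$ and is not a scalar, so its $h'$-degree is at least $1$. As $x_j'$ has $h'$-degree $1$, it is a linear form in $X$.

By Lemma \ref{linear}, there is a permutation $\pi$ under which the columns of $B_\gamma$ agree with those of $B_\beta$ up to signs. Both matrices are skew-symmetric and their graphs are connected, so all these signs are equal.

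\emph{Step 4: $\gamma=\beta$.} By Lemma \ref{kernel}, $\pi$ permutes the classes. Only $R$ has size different from $8$, so $\pi$ preserves $R$. The entries of $C$ have distinct absolute values, so $\pi$ fixes $R$ pointwise and the common sign is $+$. The row sums of $a$ distinguish the classes $I_1,\dots,I_k$, so $\pi$ preserves each of them.

Write $\pi(i,g,\epsilon)=(i,g^*,\epsilon^*)$. Comparing entries with $R$ gives
\[\chi_c(g)\gamma^c_{ir}=\chi_c(g^*)\beta^c_{ir}\qquad\text{for all }c\text{ and }r.\]
No row of $\beta^c$ is zero, so $g^*=g_ig$ for an element $g_i$ that depends only on $i$. Since $\pi$ preserves absolute values of entries,
\[a_{(i,g),(j,g')}=a_{(i,g_ig),(j,g_jg')} .\]
By \eqref{fourier} this gives $\chi_c(g_ig_j)E^c_{ij}=E^c_{ij}$. The entries $E^c_{ij}$ are odd, so all $g_i$ are equal.

Thus $\gamma^c=\chi_c(g_1)\beta^c$ for all $c$. Now $\gamma^1=\gamma^3=1$, and $\beta^1=\beta^3$ acts trivially on the nonzero space $\Q^k/\operatorname{im}E^1$. Hence $\chi_1(g_1)=\chi_3(g_1)=1$. So $g_1=1$ and $\gamma=\beta\in H$.
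\end{proof}

\begin{Corollary}
There is no computable function from exchange matrices to integers whose values at $B$ and $B'$ agree exactly when $\U(B)\cong\U(B')$. \qed
\end{Corollary}

\section{Exchange relations of Markov type and smooth affine varieties}

\subsection{A variety with many involutions}

Call a polynomial \textbf{multi-affine} if it has degree at most one in each variable. Let $o_1=(0,\dots,0)$ and $o_2=(1,\dots,1)$ in $\Q^k$.

\begin{Lemma}\label{kappa}
There is a polynomial $\kappa=x_1^2+\dots+x_k^2+\mu(x)$ over $\Q$, with $\mu$ multi-affine, such that:
\begin{itemize}
\item[(i)] $\kappa(o_c+v)=c-1+v^{\top}E^cv+(\text{terms of order}\geq3)$ for $c=1,2$;
\item[(ii)] $\kappa$ takes distinct values at the points of $\{0,1\}^k$ with exactly three entries $1$;
\item[(iii)] the coefficient of $x_1\cdots x_k$ in $\mu$ is nonzero.
\end{itemize}
\end{Lemma}

\begin{proof}
A multi-affine polynomial can be given arbitrary values on $\{0,1\}^k$. At a vertex, its value, first derivatives and mixed second derivatives are freely determined by its values at Hamming distance at most two. Since $E^c_{ii}=1$, we can therefore arrange (i) by prescribing values near $o_1$ and near $o_2$.

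As $k\geq7$, these two sets of vertices are disjoint and do not contain the points in (ii). The coefficient in (iii) is an alternating sum of all the values. So general values at the points in (ii) give (ii) and (iii).
\end{proof}

Write $\kappa=x_i^2+S_ix_i+T_i$, where $S_i$ and $T_i$ do not involve $x_i$. Let $\sigma_i$ be the automorphism of $\Q[x]$ that fixes the other variables and sends $x_i$ to $-x_i-S_i=x_i-\partial_i\kappa$. It is an involution, it fixes $\kappa$, and it satisfies the exchange relation
\begin{equation}\label{exch}
x_i\,\sigma_i(x_i)=T_i-\kappa .
\end{equation}

Let $q(z)=z(z-1)(z-b)+1$, where $b$ is a large positive integer. The roots of $q$ are close to $0$, $1$ and $b$, so their three mutual distances are distinct. Hence no affine map other than the identity permutes them. Also $\kappa$ has finitely many critical values, and a given number is a root of $q$ for at most one $b$. So we may assume that no root of $q$ is a critical value of $\kappa$. Then
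\[\OO=\Q[x_1,\dots,x_k,y]\big/\bigl(y^2-q(\kappa)\bigr)\]
is the coordinate ring of a smooth, geometrically irreducible variety $V$.

The group $F_k$ acts on $\OO$, with $s_i$ acting by $\sigma_i$ and fixing $y$. By Lemma \ref{kappa}(i) it fixes the points $(o_c,1)$ of $V$. Let $\mm_c$ be their maximal ideals. The coordinates of $x-o_c$ form a basis of $\mm_c/\mm_c^2$, and in this basis
\begin{equation}\label{cot}
F_k\ \text{ acts on }\ \mm_c/\mm_c^2\ \text{ by }\ \rho^c .
\end{equation}
Indeed, with $v=x-o_c$, we have $\sigma_i(v_i)\equiv v_i-2\sum_jE^c_{ij}v_j$ modulo $\mm_c^2$.

For a field $L\supseteq\Q$, put $\OO_L=L\otimes\OO=L[x]\oplus L[x]y$. Give it the degree function with $\deg x_i=1$ and $\deg y=3k/2$. Since $k$ is odd, nonzero elements of the two summands have different degrees, and $\deg(fg)=\deg f+\deg g$. Nonconstant elements have degree at least $1$, with equality only for polynomials of degree one in $x$. In particular $\OO_L^\times=L^\times$.

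\begin{Proposition}\label{aut}
Every $L$-automorphism $\varphi$ of $\OO_L$ fixes $\kappa$ and is defined over $\Q$. If $\varphi$ preserves the set $\{\mm_1,\mm_2\}$, then it is given by an element of $F_k$.
\end{Proposition}

\begin{proof}
\emph{Step 1: $\varphi$ fixes $\kappa$.} We may assume here that $L$ is algebraically closed. The pair $(\varphi(\kappa),\varphi(y))$ defines a morphism from $V_L$ to the elliptic curve $y^2=q(z)$.

For $i\neq j$, consider the derivation $\Delta_{ij}=\partial_j\kappa\,\partial_i-\partial_i\kappa\,\partial_j$ of $\OO_L$, with $\Delta_{ij}y=0$. It is tangent to the curves on which $\kappa$, $y$ and the $x_l$ with $l\neq i,j$ are constant. These curves are plane conics, so the morphism is constant on their components. Thus every $\Delta_{ij}$ kills $\varphi(\kappa)$ and $\varphi(y)$.

The common kernel of the $\Delta_{ij}$ is $L[\kappa]\oplus L[\kappa]y$. To see this, let $f\in L[x]$ be in the kernel, with top homogeneous part $\bar f$. The top part of $\kappa$ is a multiple of $x_1\cdots x_k$, so $x_i\partial_i\bar f=x_j\partial_j\bar f$ for all $i,j$. Hence $\bar f$ is a scalar times a power of $x_1\cdots x_k$. Subtract the corresponding multiple of a power of $\kappa$ and use induction on the degree.

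The same applies to $\varphi^{-1}$. So $\varphi$ restricts to an automorphism of the affine curve $y^2=q(z)$, where $z=\kappa$. Such an automorphism fixes the point at infinity, so it acts on $z$ by an affine map that permutes the roots of $q$. Therefore $\varphi(\kappa)=\kappa$ and $\varphi(y)=\pm y$.

\emph{Step 2: descent.} Put $f_i=\varphi(x_i)$, $d_i=\deg f_i\geq1$ and $d=\sum_id_i$. By Step 1, $\kappa(f)=\kappa(x)$, which has degree $k$. Suppose $d>k$, and say $d_1$ is the largest $d_i$.

By Lemma \ref{kappa}(iii), $\mu(f)$ has degree exactly $d$. Its top part must cancel against $\sum f_i^2$, so $2d_1\geq d$. Hence $d_1\geq d-d_1>d_j$ for all $j\neq1$. It follows that $T_1(f)$ and $\kappa(x)$ both have degree less than $2d_1$. By \eqref{exch}, the element $\varphi\sigma_1(x_1)$ has degree less than $d_1$.

Thus replacing $\varphi$ by $\varphi\sigma_1$ lowers $d$. As degrees lie in $\frac12\Z$, there is $v\in F_k$ such that $\alpha=\varphi v$ sends every $x_i$ to a polynomial of degree one in $x$.

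\emph{Step 3: the affine map $\alpha$.} Since $\alpha$ preserves the top part of $\kappa$, we have $\alpha(x_i)=c_ix_{\pi(i)}+b_i$ for a permutation $\pi$. Then $\alpha(\mu)$ is multi-affine, and the coefficients of the squares give $c_i=\pm1$. The coefficients in degree $k-1$ give $b_i\in\Q$. So $\alpha$ and $\varphi$ are defined over $\Q$.

Suppose that $\varphi$, and hence $\alpha$, preserves $\{\mm_1,\mm_2\}$. Since $\kappa(o_1)\neq\kappa(o_2)$, it preserves each of the two ideals. This forces $b_i=0$, $c_i=1$ and $\alpha(y)=y$. By Lemma \ref{kappa}(ii), $\pi$ fixes every three-element subset of $[1,k]$. So $\alpha$ is the identity.
\end{proof}

\subsection{Main theorem on smooth affine varieties}

\begin{Construction}\upshape
For $w\in F_k$, regard $\xi^1$ as an element $\ell_1$ of $\mm_1/\mm_1^2$, and $\rho^2(w)\xi^2$ as an element $\ell_2$ of $\mm_2/\mm_2^2$. Let $J_c^w$ be the preimage in $\mm_c$ of the line $\Q\ell_c$. Let $Y_w$ be the affine variety whose coordinate ring is the subring
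\[\OO\bigl[\ \tau,\ \ (\tau-1)^{-1},\ \ (\mm_1\cap\mm_2)\tau^{-1},\ \ (J_1^w\cap J_2^w)\tau^{-2}\ \bigr]\]
of $\OO[\tau^{\pm1},(\tau-1)^{-1}]$. Equations for $Y_w$ can be computed from $w$ by elimination. Write $Y_0$ for the variety attached to the empty word.
\end{Construction}

The inclusion of $\OO$ defines a morphism $Y_w\to V$.

\begin{Lemma}\label{Y}
The variety $Y_w$ is smooth and geometrically irreducible. Over any $\kk$, exactly two prime divisors $Z_1,Z_2$ of $Y_w$ are mapped to points of $V$. The function $\tau$ vanishes on them, and for $f\in\kk\otimes\OO$,
\[\operatorname{ord}_{Z_c}f\geq1\iff f\in\kk\otimes\mm_c,\qquad
\operatorname{ord}_{Z_c}f\geq2\iff f\in\kk\otimes J_c^w .\]
\end{Lemma}

\begin{proof}
Irreducibility follows from that of $V$. The open set $\tau\neq0$ is $V\times(\mathbb A^1\setminus\{0,1\})$. It is smooth, and none of its prime divisors is mapped to a point. The locus $\tau=0$ lies over the two marked points.

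Near the $c$-th point, choose \'etale coordinates $z_1,\dots,z_k$ vanishing there, with $z_1\equiv\ell_c$ modulo $\mm_c^2$. Locally $\mm_c=(z_1,\dots,z_k)$ and $J_c^w=(z_1)+\mm_c^2$. So over a neighbourhood of the point, $Y_w$ is the pullback along $z$ of the open set $\tau\neq1$ in the affine space with coordinates
\[\tau,\quad z_1/\tau^2,\quad z_2/\tau,\quad\dots,\quad z_k/\tau .\]
It is therefore smooth, and $\tau=0$ cuts out one affine space $Z_c$. The order of a function along $Z_c$ is its order for the weights $(2,1,\dots,1)$ of $z_1,\dots,z_k$. This gives the two equivalences.
\end{proof}

\begin{Theorem}\label{mainB}
The varieties $Y_w$ and $Y_0$ are isomorphic over $\kk$ if and only if $w\in\bar N_1\bar N_2$. Consequently, no algorithm decides whether a given smooth affine variety over $\Q$ is isomorphic to $Y_0$ over $\kk$.
\end{Theorem}

\begin{proof}
Write $J_c$ for the ideals attached to the empty word. By \eqref{cot}, an element $v\in F_k$ satisfies
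\begin{equation}\label{match}
v(J_1)=J_1^w\qquad\text{and}\qquad v(J_2)=J_2^w
\end{equation}
exactly when $v\in\bar N_1$ and $w^{-1}v\in\bar N_2$. Such a $v$ exists if and only if $w\in\bar N_1\bar N_2$. When it exists, extend it by $\tau\mapsto\tau$. This gives an isomorphism of the coordinate rings of $Y_0$ and $Y_w$ over $\Q$.

Conversely, let $\varphi:\kk[Y_0]\to\kk[Y_w]$ be an isomorphism of $\kk$-algebras. A unit of either ring is a unit of $\OO_\kk[\tau^{\pm1},(\tau-1)^{-1}]$, so it is a scalar times $\tau^i(\tau-1)^j$. It does not vanish or have a pole along $Z_1$, so $i=0$. The units therefore span $\kk[\tau,(\tau-1)^{-1}]$, and $\varphi$ preserves this subring.

Let $L=\kk(\tau)$. Inverting all nonzero polynomials in $\tau$, we extend $\varphi$ to a ring automorphism of $\OO_L=L\otimes\OO$ that preserves $L$. Compose it on the left with the inverse of $\varphi|_L\otimes1$. The result is an $L$-automorphism of $\OO_L$, and by Proposition \ref{aut} it is defined over $\Q$. Since $\varphi|_L\otimes1$ fixes $\OO$ pointwise, $\varphi$ itself restricts to an automorphism of $\OO$.

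So the isomorphism $Y_w\to Y_0$ covers an automorphism of $V$. It must match the prime divisors that are mapped to points. By Lemma \ref{Y}, $\varphi$ preserves $\{\mm_1,\mm_2\}$. By Proposition \ref{aut}, $\varphi|_{\OO}$ is given by an element $v\in F_k$. In particular $Z_c$ is matched with $Z_c$ for each $c$. Comparing orders of vanishing by Lemma \ref{Y} gives \eqref{match}. Hence $w\in\bar N_1\bar N_2$.

The last assertion follows from Proposition \ref{group}.
\end{proof}

\begin{Corollary}
The isomorphism problem for finitely generated commutative algebras is undecidable over $\Q$ and over $\overline{\Q}$. This remains true for smooth integral domains of a fixed dimension, with one of the two algebras fixed. \qed
\end{Corollary}

Lemma \ref{form} uses the description of $\U(B)$ as a finite intersection of Laurent rings, and the involutions $\sigma_i$ are used only as automorphisms of an affine variety. So our arguments leave the following questions open.

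\begin{Problem}\label{prob}
Is ring isomorphism undecidable for the cluster algebras generated by the cluster variables, and for finitely generated upper cluster algebras? Is isomorphism undecidable for smooth projective varieties?
\end{Problem}

\end{document}
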